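\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\Rat}{\operatorname{Rat}}
\newcommand{\Ram}{\operatorname{Ram}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ext}{{\textstyle\bigwedge}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{mainth}{Theorem}

\begin{document}

\title[Rigidity of multipliers]{Rigidity of the multipliers of periodic points in higher dimension and in positive characteristic}
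\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that the Jacobian multipliers of the cycles of an endomorphism of $\bP^N(\bC)$ of degree more than one lie in a single number field, apart from the cycles meeting some hypersurface, if and only if the endomorphism preserves a rational pluricanonical form up to a constant. This extends to every dimension the solution of Milnor's conjecture by Ji--Xie and Huguin. For $N=1$ and in every characteristic, wild ramification included, we show that maps with such a form are the only separable exceptions to McMullen's theorem on isospectral families. We also determine the separable rational functions whose multipliers lie in a finite field. All three results come from one algebraic theorem of Liv\v{s}ic type.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

In this article, we determine the endomorphisms of projective spaces whose multipliers are confined to a small field, using linear algebra on transfer operators. Let $K$ be an algebraically closed field, and let $f$ be an endomorphism of $\bP^N=\bP^N(K)$ of algebraic degree $d>1$. We write $\Fix(f^n)$ for the set of fixed points of $f^n$. The \emph{Jacobian multiplier} of a cycle of exact period $n$ is $\det Df^n(w)$, where $w$ is any point of the cycle. For $N=1$, it is the usual multiplier $(f^n)'(w)$.

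When $N=1$ and $K$ is a complete non-trivially valued field of characteristic $0$, Okuyama \cite[Theorem 1]{Oku} recovered the Lyapunov exponent of $f$ from the multipliers:
\begin{gather}
 L(f)=\frac1{nd^n}\sum_{w\in\Fix(f^n):\,(f^n)'(w)\ne0}\log|(f^n)'(w)|+O(nd^{-n}).\label{eq:oku}
\end{gather}
For applications of such formulas to the moduli space, see \cite{GOV}. Behind them lies the question of how much of $f$ itself the multipliers record.

We call $f$ \emph{exceptional} if there are an integer $r\ge1$, a non-zero rational section $\omega$ of the $r$-th power of the canonical bundle of $\bP^N$, and $c\in K^*$ such that
\begin{gather}
 f^*\omega=c\,\omega.\label{eq:exc}
\end{gather}
In that case,
\begin{gather}
 (\det Df^n(w))^r=c^n\quad\text{for every }w\in\Fix(f^n)\text{ outside the support of }\dv\omega.\label{eq:excmult}
\end{gather}
For $N=1$ the averaging in \eqref{eq:oku} is then superfluous, since all but finitely many cycles have the same exponent $(\log|c|)/r$. For $N=1$ and $K=\bC$, the exceptional maps are the power, $\pm$Chebyshev and Latt\`es maps, up to conjugacy (cf.\ \cite{Mil}).

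Our principal result is the following converse to \eqref{eq:excmult}.

\begin{mainth}\label{th:milnor}
Let $f$ be an endomorphism of $\bP^N(\bC)$ of degree $d>1$, where $N\ge1$. The following are equivalent.
\begin{enumerate}
\item[(i)] $f$ is exceptional.
\item[(ii)] For some hypersurface $Z$, the Jacobian multipliers of all cycles disjoint from $Z$ lie in one number field.
\item[(iii)] For some hypersurface $Z$, the Jacobian multipliers of all cycles disjoint from $Z$ are algebraic of bounded degree over one finitely generated subfield of $\bC$.
\end{enumerate}
If they hold, then the postcritical set of $f$ is a hypersurface of degree at most $2N+2$. If in addition no non-empty proper Zariski closed set is totally invariant under $f$, then $f$ is a Latt\`es map.
\end{mainth}

For $N=1$, Milnor \cite{Mil} conjectured that every map with integer multipliers is exceptional. This was proved by Ji--Xie \cite{JX}, and Huguin \cite{Hug} replaced the integers by any number field; see also \cite{ML} for finitely generated fields. The proofs in \cite{JX,Hug} rest on one-dimensional complex dynamics, and we are not aware of an earlier result of this kind for $N>1$. For the geometry of the pairs $(\bP^N,-\dv\omega/r)$ that occur, see \cite{MYY}.

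The same method settles the rigidity of isospectral families in dimension one over every field. Only separable maps are of interest, since all multipliers of an inseparable rational function vanish.

\begin{mainth}\label{th:mcmullen}
Let $k\subset K$ be algebraically closed fields of arbitrary characteristic, and let $f\in K(z)$ be separable of degree $d>1$. All but finitely many cycles of $f$ have their multipliers in $k$ if and only if $f$ is conjugate to a map in $k(z)$ or $f$ satisfies \eqref{eq:exc} with $c\in k^*$.
\end{mainth}

\begin{corollary}\label{cor:mcmullen}
{\rm(a)} There is $n_0$, depending only on $d$, such that over any algebraically closed field, prescribed multiplier spectra of $f,f^2,\ldots,f^{n_0}$ are realized by only finitely many conjugacy classes of separable non-exceptional rational functions $f$ of degree $d$.

{\rm(b)} Let $f$ be as in Theorem~$\ref{th:mcmullen}$, with all multipliers in $k$. If all ramification indices of $f$ are non-zero in $K$, then $f$ is conjugate to a map in $k(z)$ or is a flexible Latt\`es map.
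\end{corollary}

Here the multiplier spectrum of $f^n$ is the list of the multipliers of its fixed points, with multiplicities. A flexible Latt\`es map is a map induced on $E/\{\pm1\}$ by $P\mapsto mP+Q$, where $E$ is an elliptic curve, $m\in\bZ$ and $2Q=0$.

In characteristic $0$, Theorem \ref{th:mcmullen} is due to McMullen \cite{McM}; another proof is in \cite{JX}. In characteristic $p>d$, Levy \cite{Lev} proved finiteness outside finitely many unspecified spectra, and he suggested that (b) should hold. In characteristic $\ne2$, Zhang \cite{Zha} reconstructs a \emph{generic} map from the periods one and two. The exceptional case cannot be dispensed with: the maps $az+g(z)^p$ with $a\ne0$ (noted in \cite{Lev}) and $z^mg(z)^p$ with $p\nmid m$ rescale $\rd z$ and $\rd z/z$ respectively, and they form families of arbitrarily large dimension.

McMullen's proof goes through Thurston's rigidity of postcritically finite maps, which is false under the ramification hypothesis of (b). Indeed, in odd characteristic $p=2a-1$, the map
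\begin{gather*}
 f_t(z)=t\,\frac{(z-1)^a(z+t)^{a-1}}{(z-t)^a(z+1)^{a-1}}
 \quad\text{satisfies}\quad
 \frac{f_t'}{f_t}=\frac{(1-t^2)z}{(z^2-1)(z^2-t^2)},
\end{gather*}
so for $t\ne0,\pm1$ it is tamely ramified, with postcritical set $\{0,1,t,\infty\}$.

Our last result is the counterpart of Milnor's conjecture in positive characteristic.

\begin{mainth}\label{th:finite}
Let $K$ have characteristic $p>0$, and let $f\in K(z)$ be separable of degree $d>1$. All but finitely many cycles of $f$ have their multipliers in one finite field if and only if $f$ satisfies \eqref{eq:exc} with $c=1$.
\end{mainth}

The common tool is Proposition \ref{th:livsic}. Like Liv\v{s}ic's theorem \cite{Liv}, it turns an identity at periodic points into a statement about cocycles, but its proof uses neither hyperbolicity nor an absolute value. The algebra of operators in it is modelled on the Cartier algebras of \cite{Bli}, with a lift of $f$ in place of the Frobenius. The traces are of the kind used in \cite{And} and, for rational maps, in \cite{LSY}. Modules are separated by the density theorem, as in the Brauer--Nesbitt theorem.

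\subsection*{Organization of this article}
Section \ref{sec:background} collects facts on lifts, cocycles and exceptional maps. Section \ref{sec:milnor} contains Proposition \ref{th:livsic} and the proof of Theorem \ref{th:milnor}. Theorem \ref{th:mcmullen} and Corollary \ref{cor:mcmullen} are proved in Section \ref{sec:mcmullen}, and Theorem \ref{th:finite} in Section \ref{sec:finite}.

\section{Background}\label{sec:background}

Unless stated otherwise, $K$ has any characteristic.

\subsection*{Homogeneous lifts}
Let $F:K^{N+1}\to K^{N+1}$ be a homogeneous lift of $f$. It is a finite morphism. Put $R:=K[x_0,\ldots,x_N]$, let $\cK$ be its fraction field, and set $\sigma(u):=u\circ F$. For $u\in R$ we have $\deg\sigma u=d\deg u$. Since $F$ is finite, $\sigma$ sends polynomials without a common factor to polynomials without a common factor. In particular, the fixed field of $\sigma$ in $\cK$ is $K$.

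The components of $F^n$ form a homogeneous system of parameters, so $R$ is free over $\sigma^nR$ with a finite homogeneous basis $(b_i)$. This is also a basis of $\cK$ over $\sigma^n\cK$. We define the \emph{digit maps $S_i:\cK\to\cK$ of level $n$} by $v=\sum_ib_i\,\sigma^n(S_iv)$. By homogeneity,
\begin{gather}
 S_iv\in R\quad\text{and}\quad\deg S_iv\le d^{-n}\deg v\quad\text{for }v\in R.\label{eq:digit}
\end{gather}

Let $\cK_0$ be the function field of $\bP^N$. Then $\cK\subset\cK_0((x_0))$, and $\sigma$ sends a term of order $\nu$ to a term of order $d\nu$. This gives two descent principles.
\begin{enumerate}
\item[(D1)] If $a,b,g\in\cK_0$ and $u\in\cK$ solves $a\sigma u-bu=g$, then so does the term of order $0$ of $u$.
\item[(D2)] If $b\in\cK^*$ is homogeneous and $u\in\cK^*$ solves $\sigma u=bu$, then so does the lowest term of $u$. That term is homogeneous of degree $(\deg b)/(d-1)$.
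\end{enumerate}

\subsection*{Fixed point schemes}
Let $I_n\subset R$ be the ideal generated by the $\sigma^nx_i-x_i$. For $n\ge1$, the algebra $R/I_n$ is a finite complete intersection. By Scheja--Storch \cite{SS}, it carries a linear form $\rho$ such that the pairing $\rho(uv)$ is non-degenerate and $\rho(u\det(DF^n-\Id))$ is the trace of multiplication by $u$. Nilpotent elements have trace $0$, so
\begin{gather}
 P\det(\Id-DF^n)\in I_n\quad\text{if }P\in R\text{ vanishes on }\Fix(F^n).\label{eq:socle}
\end{gather}
Put $J:=\det DF$. If $x\in\Fix(F^n)\setminus\{0\}$ lies over $w\in\bP^N$, then Euler's identity gives
\begin{gather}
 \det DF^n(x)=d^n\det Df^n(w).\label{eq:euler}
\end{gather}

\subsection*{Cocycles and their modules}
A \emph{cocycle} is a matrix $A\in\mathrm{GL}_r(\cK)$. We put
\begin{gather*}
 A^{[n]}:=\sigma^{n-1}(A)\cdots\sigma(A)A.
\end{gather*}
For example, $(DF)^{[n]}=DF^n$. For $n\ge0$, let $\cA_n$ be the set of additive maps $T:\cK\to\cK$ with $T(\sigma^n(u)v)=uT(v)$ for all $u,v\in\cK$. Composition makes $\cA:=\bigoplus_{n\ge0}\cA_n$ a $K$-algebra with $\cA_0=\cK$.

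The digit maps of level $n$ belong to $\cA_n$, and $T=\sum_iT(b_i)S_i$ for every $T\in\cA_n$. Hence $cT(R)\subset R$ for some $c\in R\setminus\{0\}$. Also, if $T(R)\subset R$, then
\begin{gather}
 \deg Tv\le d^{-n}\deg v+O(1)\quad\text{for }v\in R.\label{eq:contract}
\end{gather}

For a cocycle $A$ of size $r$, let $M_A$ be $\cK^r$ with the action
\begin{gather*}
 T\cdot v:=T(A^{[n]}v)\quad(T\in\cA_n),
\end{gather*}
where $T$ is applied to each entry. Since $A^{[n+m]}=\sigma^m(A^{[n]})A^{[m]}$, this is a left $\cA$-module, of length at most $r$. The digit maps of level $1$ give $Av=\sum_ib_i\,\sigma(S_i\cdot v)$. From this and the definition of $\cA_n$, we see that
\begin{itemize}
\item the submodules of $M_A$ are the $\cK$-subspaces $W$ such that $AW$ is the $\cK$-span of $\sigma(W)$, and
\item the homomorphisms $M_A\to M_B$ are the matrices $U$ with $\sigma(U)A=BU$.
\end{itemize}
Neither description changes when all cocycles are multiplied by one element of $\cK^*$. Choosing an adapted basis, we see that every subquotient of $M_A$ is again the module of a cocycle.

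For $a\in\cK^*$, the module $M_a$ is simple with endomorphism ring $K$, and $M_a\cong M_b$ if and only if $b/a=\sigma u/u$ for some $u\in\cK^*$. We call $M_1$ the \emph{trivial} module. The composition factors of a triangular cocycle are given by its diagonal entries. A module is \emph{uniserial} if its submodules are totally ordered.

\subsection*{Exceptional maps}
For an irreducible hypersurface $E\subset\bP^N$, let $e_E$ be its multiplicity in the pullback of $f(E)$. We call $f$ \emph{tame} if it is separable and its ramification divisor $\Ram_f$ equals $\sum_E(e_E-1)E$. This holds if the characteristic is $0$ or exceeds $d^N$. It also holds if $N=1$ and all $e_E$ are non-zero in $K$. The next lemma is the usual orbifold computation.

\begin{lemma}\label{th:orbifold}
Let $f$ be tame and satisfy \eqref{eq:exc}, and write $\Delta:=-\dv\omega/r=\sum_E\delta_EE$. Then each $\delta_E$ is either $1$ or $1-1/\nu$, for a positive integer $\nu\le d^{N(2N+2)}$ which is a product of ramification indices. The support of $\Delta$ has degree at most $2N+2$, is forward invariant, and contains the critical values.
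\end{lemma}

\begin{proof}
We have $\deg\Delta=N+1$ and $f^*\Delta-\Delta=\Ram_f$, that is,
\begin{gather}
 1-\delta_E=e_E(1-\delta_{f(E)}).\label{eq:orb}
\end{gather}
Fix $E$, and consider the components of all the $f^{-n}(E)$, $n\ge0$. If they all lie in the support of $\Delta$, then they are finite in number, so $f$ permutes them. Then $(f^n)^*E=d^nE$ for some $n\ge1$, and \eqref{eq:orb} gives $\delta_E=1$.

Otherwise, take a shortest chain $E_n\mapsto\cdots\mapsto E_0=E$ with $\delta_{E_n}=0$. Then $1-\delta_E=1/(e_{E_1}\cdots e_{E_n})$. So all non-zero coefficients lie in $[1/2,1]$, and the support has degree at most $2N+2$. Since $E_0,\ldots,E_{n-1}$ are distinct components of it, we have $n\le2N+2$; also $e_{E_i}\le d^N$. The last two assertions follow from \eqref{eq:orb}.
\end{proof}

Suppose that the characteristic is $0$ or exceeds $d^N$. Then $J\ne0$, and
\begin{gather*}
 \Omega:=\sum_i(-1)^ix_i\,\rd x_0\wedge\cdots\wedge\widehat{\rd x_i}\wedge\cdots\wedge\rd x_N
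\end{gather*}
satisfies $F^*\Omega=(J/d)\Omega$. Writing $\omega=\Omega^r/u$, we see that $f$ is exceptional if and only if
\begin{gather}
 J^ru=c'\sigma u\label{eq:exccone}
\end{gather}
for some $r\ge1$, some $c'\in K^*$ and some homogeneous $u\in\cK^*$ of degree $r(N+1)$. By Lemma \ref{th:orbifold}, we may then take $r=r_0:=(d^{N(2N+2)})!$ and let $u\in R$ be an equation of $r_0\Delta$.

\subsection*{Equilibrium measure}
For the following facts, see \cite{DS}. An endomorphism of a complex projective space of degree $d>1$ has an invariant ergodic probability measure $\mu$, its equilibrium measure, which gives no mass to hypersurfaces. The iterated preimages of Lebesgue almost every point equidistribute towards $\mu$. By Briend--Duval \cite{BrD}, all Lyapunov exponents of $\mu$ are at least $(\log d)/2$, and the repelling periodic points equidistribute towards $\mu$. By Berteloot--Dupont \cite{BD}, the map is a Latt\`es map if $\mu$ is absolutely continuous.

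\section{Proof of Theorem \ref{th:milnor}}\label{sec:milnor}

The strategy is to reduce $f$ modulo a large prime. Condition (iii) then says that a power of $J$ has product $1$ along the cycles. We first develop, in any characteristic, the tool that converts this into \eqref{eq:exccone}. We write $[x^\alpha]v$ for the coefficient of the monomial $x^\alpha$ in $v\in R$.

\begin{lemma}\label{th:trace}
Let $n\ge1$, let $T\in\cA_n$ satisfy $T(R)\subset R$, and let $P\in I_n$. Then
\begin{gather*}
 \sum_\alpha[x^\alpha]T(Px^\alpha)=0.
\end{gather*}
\end{lemma}

\begin{proof}
All the sums in question are finite by \eqref{eq:contract}. By linearity we may take $P=(\sigma^nx_i-x_i)Q$ with $Q\in R$. The sum is then
\begin{gather*}
 \sum_\alpha[x^\alpha]\bigl(x_iT(Qx^\alpha)\bigr)-\sum_\beta[x^\beta]T(Qx_ix^\beta).
\end{gather*}
The substitution $x^\alpha=x_ix^\beta$ shows that these two sums are equal.
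\end{proof}

\begin{proposition}\label{th:livsic}
Let $A$ be an upper triangular cocycle of size $r$ such that $M_A$ is uniserial. Let $B$ be any cocycle, and let $\ell$ be a linear form, with coefficients in $K$, on matrices of the size of $B$. Suppose that for some $\phi\in R\setminus\{0\}$,
\begin{gather}
 \phi^{[n]}\cdot\bigl((A^{[n]})_{1r}-\ell(B^{[n]})\bigr)\in I_n\quad\text{for every }n\ge1.\label{eq:hyp}
\end{gather}
Then $M_A$ is a subquotient of a finite direct sum of copies of $M_B$. In particular, if $r=1$, then $M_A$ is a composition factor of $M_B$.
\end{proposition}

\begin{proof}
Multiply $\phi$ by a common denominator of $A$ and $B$, and replace $A,B$ by $\phi A,\phi B$. We may thus assume that $\phi=1$ and that the entries of $A$ and $B$ are polynomials, of degree at most an integer $\delta$. The entries of $A^{[n]}$ and $B^{[n]}$ then have degree at most $\delta d^n$.

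We denote standard basis vectors by $e_j$. The submodules of $M_A$ are the spans of $e_1,\ldots,e_j$. So $e_r$ generates $M_A$, and every non-zero submodule contains $e_1$. Suppose that the conclusion fails.

We claim that for every $\beta$ with $|\beta|\le\delta$, there is $T^\beta\in\cA$ such that, for all $|\alpha|\le\delta$ and all $j$,
\begin{gather}
 T^\beta\cdot(x^\alpha e_r)=\begin{cases}e_1&\text{if }\alpha=\beta\\0&\text{if }\alpha\ne\beta\end{cases}\quad\text{in }M_A,
 \qquad T^\beta\cdot(x^\alpha e_j)=0\quad\text{in }M_B.\label{eq:closing}
\end{gather}
The unique simple quotient of $M_A$ has endomorphism ring $K$, and the images of the $x^\alpha e_r$ in it are $K$-linearly independent. By Jacobson's density theorem, an element of $\cA$ can send these images to arbitrary values. By Nakayama's lemma, the tuple $(x^\alpha e_r)_{|\alpha|\le\delta}$ therefore generates $\bigoplus_{|\alpha|\le\delta}M_A$. So some $T'\in\cA$ sends $x^\beta e_r$ to $e_r$ and kills the other $x^\alpha e_r$ with $|\alpha|\le\delta$.

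Let $\mathfrak a$ be the left ideal annihilating the finitely many elements $T'\cdot(x^\alpha e_j)$ of $M_B$ with $|\alpha|\le\delta$. Then $\cA/\mathfrak a$ embeds in a finite direct sum of copies of $M_B$. If $\mathfrak a\cdot e_r=0$ in $M_A$, then $M_A$ is a quotient of $\cA/\mathfrak a$, contrary to our assumption. So the submodule $\mathfrak a\cdot e_r$ contains $e_1$, say $T''\cdot e_r=e_1$ with $T''\in\mathfrak a$. Now $T^\beta:=T''T'$ proves the claim.

Write $T^\beta=\sum_mT^\beta_m$ with $T^\beta_m\in\cA_m$. Choose $c\in R\setminus\{0\}$ such that each of the finitely many maps $cT^\beta_m$ preserves $R$. Let $S$ be a digit map of level $n\ge1$, and put $U_m:=S\circ cT_m^\beta\in\cA_{n+m}$. In $M_A$ we have
\begin{gather*}
 U_m\cdot(x^\alpha e_j)=S\bigl(A^{[n]}\,cT^\beta_m(A^{[m]}x^\alpha e_j)\bigr),
\end{gather*}
and likewise in $M_B$. By \eqref{eq:digit} and \eqref{eq:contract}, the entries of these vectors have degree at most
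\begin{gather}
 \delta+d^{-n}(|\alpha|+C),\label{eq:degree}
\end{gather}
where $C\ge\deg c$ is independent of $n,S,\alpha,\beta,m$ and $j$. Fix $n$ with $d^n>\delta+1+C$. Then \eqref{eq:degree} is less than $|\alpha|$ whenever $|\alpha|>\delta$.

Apply Lemma \ref{th:trace} to $U_m$ and $(A^{[n+m]})_{1r}-\ell(B^{[n+m]})$, and sum over $m$. With $U:=\sum_mU_m$ and $\ell(X)=\sum\ell_{ij}X_{ij}$, we obtain
\begin{gather*}
 \sum_\alpha[x^\alpha]\bigl(U\cdot(x^\alpha e_r)\bigr)_1
 =\sum_{i,j}\ell_{ij}\sum_\alpha[x^\alpha]\bigl(U\cdot(x^\alpha e_j)\bigr)_i.
\end{gather*}
Here the left side is computed in $M_A$ and the right side in $M_B$. The terms with $|\alpha|>\delta$ vanish by the choice of $n$. By \eqref{eq:closing}, what remains is
\begin{gather*}
 [x^\beta]S(a^{[n]}c)=0,\quad\text{where }a:=A_{11}\ne0.
\end{gather*}
This holds for all $|\beta|\le\delta$, and $\deg S(a^{[n]}c)<\delta+1$ by \eqref{eq:digit}. So every digit map of level $n$ kills $a^{[n]}c$. Hence $a^{[n]}c=0$, which is a contradiction.
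\end{proof}

The next two lemmas control the extra factor $\det(\Id-DF^n)$ in \eqref{eq:socle}.

\begin{lemma}\label{th:expanding}
If $K=\bC$ and $1\le j\le N+1$, then the module of the cocycle $A=\ext^jDF$ has no trivial composition factor.
\end{lemma}

\begin{proof}
The map $F$ extends to an endomorphism of $\bP^{N+1}$, whose equilibrium measure $\mu$ has compact support in $\bC^{N+1}$. Its Lyapunov exponents are positive, so $\|A^{[n]}(x)^{-1}\|\to0$ for $\mu$-almost every $x$.

A trivial factor gives a submodule $W$ and a vector $v\notin W$ such that $Av-\sigma v$ lies in the span of $\sigma(W)$. For $x$ outside a hypersurface, the fibres $W_x$ and the values $v(x)\notin W_x$ are defined, and
\begin{gather*}
 A(x)W_x=W_{F(x)},\qquad A(x)v(x)-v(F(x))\in W_{F(x)}.
\end{gather*}
Almost every orbit avoids this hypersurface. So the distance $\kappa(x)\in(0,\infty)$ from $v(x)$ to $W_x$ satisfies $\kappa(x)\le\|A^{[n]}(x)^{-1}\|\,\kappa(F^n(x))$ almost everywhere. Hence $\kappa\circ F^n\to\infty$ almost everywhere, which contradicts the invariance of $\mu$.
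\end{proof}

\begin{lemma}\label{th:bounded}
Fix $N,d,r,\delta$, and let $A$ be a cocycle of size $r$ with polynomial entries of degree at most $\delta$. The existence of a trivial composition factor of $M_A$ is a constructible condition on the coefficients of $F$ and $A$, defined over $\bZ$ and independent of $K$.
\end{lemma}

\begin{proof}
Let $W$ be a submodule of dimension $s$, and let $w\in\ext^sR^r$ be its Pl\"ucker vector, chosen with coprime entries. Then $(\ext^sA)w=a\,\sigma w$ for some $a\in\cK^*$. The entries of $\sigma w$ are coprime, so $a\in R$. Comparing degrees gives $\deg a+d\deg w\le r\delta+\deg w$. Hence $a$ and $w$ have degree at most $r\delta$.

If $W'\subset W$ is a submodule of codimension one, with data $w',a'$, then $W/W'\cong M_{a/a'}$. This module is trivial exactly when
\begin{gather*}
 a\,u_1\,\sigma u_2=a'\,u_2\,\sigma u_1
\end{gather*}
for some non-zero $u_1,u_2\in R$, which we may take coprime. Then $\sigma u_1$ divides $au_1$ and $\sigma u_2$ divides $a'u_2$, so $u_1,u_2$ also have degree at most $r\delta$.

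Thus a trivial factor exists if and only if, for some $s$, there are non-zero $w,w',a,a',u_1,u_2$ of degree at most $r\delta$ satisfying the above equations together with the Pl\"ucker and incidence relations. Chevalley's theorem finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{th:milnor}$]
Assume (i). By \eqref{eq:excmult}, the Jacobian multipliers away from $\dv\omega$ lie in $\bQ(c^{1/r},e^{2\pi i/r})$. Some repelling periodic point lies outside $\dv\omega$, so $|c|>1$. The same holds for the image of $c$ under any automorphism of $\bC$, so $c$ is algebraic. Hence (ii) holds, and (ii) clearly implies (iii).

Now assume (iii), with the field $L$ and the degree bound $D$, and suppose that $f$ is not exceptional. Let $\phi$ be an equation of $Z$, of positive degree. Enlarging $L$, choose a finitely generated normal ring $\cO$ with fraction field $L$ which contains the coefficients of $F$ and $\phi$. We arrange that $(d^N)!$, the resultant of $F$, and some coefficient of $\phi$ are units in $\cO$.

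The solvability of \eqref{eq:exccone} with $r=r_0$ and $u\in R$ is a constructible condition. By this and Lemmas \ref{th:expanding} and \ref{th:bounded}, there is a maximal ideal $\mathfrak m\subset\cO$ such that, over an algebraic closure of the finite field $\cO/\mathfrak m$,
\begin{enumerate}
\item[(1)] the reduction $\bar f$ is not exceptional, and
\item[(2)] for $j\ge1$, the module of $\ext^jD\bar F$ has no trivial composition factor.
\end{enumerate}

Put $q:=(\#\cO/\mathfrak m)^{D!}$. We claim that $\bar J^{[n]}(\bar x)\in\bF_q$ for every $\bar x\in\Fix(\bar F^n)$ with $\bar\phi^{[n]}(\bar x)\ne0$. The fixed point scheme of $F^n$ is finite over $\cO$, because the resultant is a unit. It is flat, being a relative complete intersection. So $\bar x$ is a specialization of some $x\in\Fix(F^n)$ whose coordinates are integral over $\cO$. Since $\phi^{[n]}(x)\ne0$, we have $x\neq0$, and the cycle below $x$ avoids $Z$. By \eqref{eq:euler}, the minimal polynomial of $J^{[n]}(x)$ over $L$ has degree at most $D$. Its coefficients lie in $\cO$ by normality, and reducing it modulo $\mathfrak m$ proves the claim.

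We now work with the reduction, and omit the bars. Let $\psi:=J^{(q-1)l}$, where $l\ge1$. By the claim, $(\phi J)^{[n]}(1-\psi^{[n]})$ vanishes on $\Fix(F^n)$. So \eqref{eq:socle} gives
\begin{gather*}
 (\phi J)^{[n]}\,(1-\psi^{[n]})\sum_{j=0}^{N+1}(-1)^j\operatorname{tr}\bigl(\ext^jDF\bigr)^{[n]}\in I_n\quad\text{for every }n\ge1.
\end{gather*}
After expansion, this is \eqref{eq:hyp} for $A=1$ and
\begin{gather*}
 B=\bigoplus_{j\ge1}\ext^jDF\ \oplus\ \bigoplus_{j\ge0}\psi\,\ext^jDF.
\end{gather*}
By Proposition \ref{th:livsic}, $M_B$ has a trivial composition factor, and by (2) this factor occurs in the second sum. Hence $M_{1/\psi}$ is a composition factor of the module of $\bigoplus_{j\ge0}\ext^jDF$.

That module has finite length and does not depend on $l$. So two values of $l$ give isomorphic modules $M_{1/\psi}$, and $J^r=\sigma u/u$ for some $r\ge1$ and $u\in\cK^*$. By (D2) we may take $u$ homogeneous of degree $r(N+1)$. This is \eqref{eq:exccone}, which contradicts (1). Hence (iii) implies (i).

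It remains to prove the last two assertions. The one on the postcritical set follows from Lemma \ref{th:orbifold}. For the other, consider the absolutely continuous measure $m:=|\omega|^{2/r}$, which satisfies $f^*m=|c|^{2/r}m$. The set of points near which $m$ is not finite is a proper Zariski closed set, being the zero set of a multiplier ideal. It is totally invariant because $f$ is finite and open. If it is empty, then $m$ is finite, and comparing masses gives $f^*m=d^Nm$. By the equidistribution of preimages, $m$ is a multiple of the equilibrium measure of $f$. So $f$ is a Latt\`es map by \cite{BD}.
\end{proof}

\section{Proof of Theorem \ref{th:mcmullen}}\label{sec:mcmullen}

Let $N=1$, and let $f$ be separable. Since $f$ is not injective, some point is not periodic. We choose the coordinate $z=x_1/x_0$ so that $\infty$ is such a point. Put $\lambda:=f'\in K(z)^*$. Then $\lambda^{[n]}=(f^n)'$ is regular at each point of $\Fix(f^n)$.

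We use the following substitute for \eqref{eq:socle}, which does not involve $DF$.

\begin{lemma}\label{th:reduced}
Let $C$ be a cocycle with entries in $K(z)$, and let $\ell$ be a linear form with coefficients in $K$. Suppose that there is a finite set $Z$ such that $\ell(C^{[n]})$ vanishes on $\Fix(f^n)\setminus Z$ for all $n\ge1$. Then there is $\phi\in R\setminus\{0\}$ such that
\begin{gather*}
 \phi^{[n]}(1-\lambda^{[n]})\,\ell(C^{[n]})\in I_n\quad\text{for every }n\ge1.
\end{gather*}
\end{lemma}

\begin{proof}
Choose non-zero binary forms $\phi_1,\phi_2$ such that the entries of $\phi_1C$ are forms vanishing on $Z$, and $\phi_2\lambda$ is a form. The form $\ell((\phi_1C)^{[n]})$ vanishes on all of $\Fix(f^n)$. At a fixed point of multiplicity $e$, the form $\phi_2^{[n]}(1-\lambda^{[n]})$ vanishes to order at least $e-1$. So the product of the two is divisible by $x_1\sigma^n(x_0)-x_0\sigma^n(x_1)\in I_n$. Take $\phi:=\phi_1\phi_2$.
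\end{proof}

We are going to differentiate multipliers with respect to a parameter. In characteristic $p$, we must first extract $p$-th roots from the cocycle $\lambda$.

\begin{lemma}\label{th:root}
Suppose that $f$ is not exceptional. Then there are $h,u\in K(z)^*$ and an integer $q\ge1$ such that $\lambda=h^q\sigma u/u$ and
\begin{gather}
 \rd h/h\ne f^*\eta-\eta\quad\text{for every rational $1$-form }\eta.\label{eq:nonsplit}
\end{gather}
\end{lemma}

\begin{proof}
Put $D:=\dv\lambda$. We cannot have
\begin{gather}
 rD=f^*E-E\quad\text{for an integer $r\ge1$ and a divisor }E.\label{eq:torsion}
\end{gather}
Otherwise $\deg E=0$, say $E=\dv v$, and $\omega=(\rd z)^r/v$ satisfies \eqref{eq:exc}.

In characteristic $0$, take $h=\lambda$. If \eqref{eq:nonsplit} fails, then taking residues gives $D=f^*E-E$ for a divisor $E$ with coefficients in $K$. Applying a $\bQ$-linear projection $K\to\bQ$ yields \eqref{eq:torsion}.

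Let the characteristic be $p>0$. The Cartier operator $\mathcal C$ on rational $1$-forms is additive and commutes with $f^*$, and its fixed forms are exactly the forms $\rd v/v$. Suppose that $\rd h/h=f^*\eta-\eta$. Then $\eta-\mathcal C\eta$ is invariant under $f^*$, so it is $0$, and $\eta=\rd v/v$ for some $v$. It follows that $hv/\sigma v$ is a $p$-th power.

Starting from $h=\lambda$ and repeating this, we see that if the lemma fails, then for every $s\ge1$ there is a divisor $E_s$ with
\begin{gather*}
 D\equiv f^*E_s-E_s\pmod{p^s}.
\end{gather*}
Let $\Sigma$ consist of the support of $D$ and the critical points of $f$, and let $Y$ be the support of $E_s$ modulo $p^s$. A point of $Y\setminus f(\Sigma)$ has $d$ distinct preimages, and the congruence puts them all in $Y$. So $d(\#Y-\#\Sigma)\le\#Y$, and $\#Y\le2\#\Sigma$. Fix $n$ with $d^n>2\#\Sigma$. The same observation then shows that
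\begin{gather*}
 Y\subset\Sigma':=f(\Sigma)\cup\cdots\cup f^n(\Sigma),
\end{gather*}
and $\Sigma'$ is independent of $s$. Hence the class of $D$ in $\operatorname{Div}(\bP^1)/(f^*-1)\bZ^{\Sigma'}$ is divisible by every $p^s$. This group is the direct sum of a free abelian group and a finite group, so the class is torsion. That is \eqref{eq:torsion}, a contradiction.
\end{proof}

Suppose that $f$ is not exceptional, and fix $h$ as in Lemma \ref{th:root}. A \emph{deformation} $(f_t,h_t)$ of $(f,h)$ over $K[[t]]$ consists of $f_t\in\Rat_d(K[[t]])$ reducing to $f$, and of $h_t$ reducing to $h$, where $h_t$ is a quotient of two polynomials in $K[[t]][z]$ with non-zero reductions. Each $w\in\Fix(f^n)$ with $\lambda^{[n]}(w)\ne1$ lifts to a unique fixed point $w_t$ of $f_t^n$. We call the deformation \emph{isospectral} if
\begin{gather}
 \prod_{i=0}^{n-1}h_t(f_t^i(w_t))=h^{[n]}(w)\label{eq:iso}
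\end{gather}
for all $n$ and all such $w$ outside a finite set independent of $n$. We use the same terms over $K[\epsilon]$, where $\epsilon^2=0$.

\begin{lemma}\label{th:firstorder}
Let $(f+\epsilon g,\,h(1+\epsilon\gamma))$ be an isospectral deformation.
\begin{enumerate}
\item[(a)] We have $g=\xi\circ f-f'\xi$ for a regular vector field $\xi\,\partial_z$ on $\bP^1$.
\item[(b)] If $g=0$, then $\gamma=v\circ f-v$ for some $v\in K(z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $f$ is not exceptional, (D2) shows that $M_{\lambda^j}$ is non-trivial for every $j\ge1$.

(a) Define $A$ and $P_n,Q_n,G_n$ by
\begin{gather*}
 A:=\begin{pmatrix}1&h'/h&\gamma\\0&\lambda&g\\0&0&1\end{pmatrix},\qquad
 A^{[n]}=\begin{pmatrix}1&P_n&Q_n\\0&\lambda^{[n]}&G_n\\0&0&1\end{pmatrix}.
\end{gather*}
The $n$-th iterate of $f+\epsilon g$ sends $z+\epsilon y$ to $f^n(z)+\epsilon(\lambda^{[n]}y+G_n)$. The product of $h(1+\epsilon\gamma)$ over the first $n$ points of this orbit is $h^{[n]}(1+\epsilon(P_ny+Q_n))$. At the fixed point lifting $w$, we have $y=G_n/(1-\lambda^{[n]})$. So \eqref{eq:iso} says that
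\begin{gather*}
 Q_n+H_n=0\quad\text{at }w,\qquad\text{where }H_n:=P_nG_n-\lambda^{[n]}Q_n.
\end{gather*}
Note that $H_n$ is an entry of $(\ext^2A)^{[n]}$.

The function $(1-\lambda^{[n]})(Q_n+H_n)$ vanishes on $\Fix(f^n)$ outside a fixed finite set, now also where $\lambda^{[n]}=1$. Lemma \ref{th:reduced} gives
\begin{gather*}
 \phi^{[n]}(1-\lambda^{[n]})^2(Q_n+H_n)\in I_n.
\end{gather*}
This is \eqref{eq:hyp} for
\begin{gather*}
 B=\lambda A\oplus\lambda^2A\oplus\ext^2A\oplus\lambda\,\ext^2A\oplus\lambda^2\,\ext^2A.
\end{gather*}
The cocycle $\ext^2A$ is triangular with diagonal $(\lambda,1,\lambda)$. So $M_B$ has exactly one trivial composition factor.

Call a module $M$ of finite length \emph{thin} if it has submodules $M'\subset M''$ such that all composition factors of $M''/M'$ are trivial, while none of those of $M'$ or $M/M''$ is. Thinness passes to finite direct sums, submodules and quotients, and $M_B$ is thin. A uniserial module with successive factors $M_1,M_\lambda,M_1$ is not thin. By Proposition \ref{th:livsic}, $M_A$ is therefore not uniserial.

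Let $W_j$ be the span of $e_1,\ldots,e_j$. We claim that one of the extensions $W_2$ and $M_A/W_1$ splits. If not, consider a submodule $W\not\subset W_2$. We get $W+W_1=M_A$, hence $(W\cap W_2)+W_1=W_2$, hence $W\supset W_2$, and so $W=M_A$. Then $M_A$ would be uniserial.

A splitting of $W_2$ is a solution $\eta\in\cK$ of $h'/h=\lambda\sigma\eta-\eta$. This is excluded by (D1) and \eqref{eq:nonsplit}. So $M_A/W_1$ splits, which means that $g=\sigma\xi-\lambda\xi$ for some $\xi\in\cK$. By (D1) we may take $\xi\in K(z)$.

Now $g$ is a regular section of $f^*T\bP^1$, and $Df:T\bP^1\to f^*T\bP^1$ is regular. So the polar divisor $E$ of $\xi\,\partial_z$ satisfies $f^*E\le E$. Comparing degrees gives $E=0$.

(b) Now take $A:=\left(\begin{smallmatrix}1&\gamma\\0&1\end{smallmatrix}\right)$. As before, $\phi^{[n]}(1-\lambda^{[n]})^2(A^{[n]})_{12}\in I_n$ for a suitable $\phi$. This is \eqref{eq:hyp} for $B=\lambda A\oplus\lambda^2A$, and $M_B$ has no trivial factor. So $M_A$ is not uniserial, and hence it splits. Thus $\gamma=\sigma v-v$, where we may take $v\in K(z)$ by (D1).
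\end{proof}

We recall from Silverman \cite{Sil} that $\Rat_d$ has an affine geometric quotient under conjugation, whose points over an algebraically closed field are the conjugacy classes. We also recall that the elementary symmetric functions of the multiplier spectra are regular functions on $\Rat_d$ over $\bZ$.

\begin{proof}[Proof of Theorem $\ref{th:mcmullen}$]
The ``if'' part is clear from \eqref{eq:excmult}. Conversely, suppose that all but finitely many cycles have their multipliers in $k$. If $f$ is exceptional, then $c\in k$ by \eqref{eq:excmult}, since $f$ has infinitely many cycles. So suppose that $f$ is not exceptional. It is enough to show that $\theta(f)\in k$ for every conjugation-invariant regular function $\theta$ on $\Rat_d$ over $k$.

Suppose that $\theta(f)\notin k$. Let $L\subset K$ be generated over $k$ by the coefficients of $f$ and $h$. Write $L=k(Y)$, where $Y$ is a smooth affine variety on which $\theta(f)$ is regular. The inclusion $L\subset K$ is a point $y\in Y(K)$. The function $\theta(f)$ is non-constant on the smooth irreducible variety $Y_K$, so it is non-constant along some formal arc through $y$. This arc defines a $k$-homomorphism
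\begin{gather*}
 \tau:L\to K[[t]]\quad\text{with}\quad\tau(a)\equiv a\bmod t\quad\text{and}\quad\tau(\theta(f))\ne\theta(f).
\end{gather*}
By Hensel's lemma, $\tau$ extends to the separable closure of $L$ in $K$, still with $\tau(a)\equiv a$.

Apply $\tau$ to the coefficients of $(f,h)$ to get a deformation $(f_t,h_t)$. We claim that it is isospectral. A point $w\in\Fix(f^n)$ with $\lambda^{[n]}(w)\ne1$ is separable over $L$, and $w_t=\tau(w)$. Outside a finite set we have $h^{[n]}(w)^q=\lambda^{[n]}(w)\in k$. So $h^{[n]}(w)$ lies in $k$ and is fixed by $\tau$, which is \eqref{eq:iso}.

Consider the following two operations on deformations:
\begin{itemize}
\item replacing $(f_t,h_t)$ by $(\psi^{-1}\circ f_t\circ\psi,\,h_t\circ\psi)$, where $\psi\in\mathrm{PGL}_2(K[[t]])$ reduces to the identity;
\item multiplying $h_t$ by $u/(u\circ f_t)$, where $u=1+t^\nu v$ with $\nu\ge1$ and $v\in K(z)$.
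\end{itemize}
Both preserve isospectrality and the value $\theta(f_t)$.

Suppose that $(f_t,h_t)\equiv(f,h)\bmod t^\nu$ for some $\nu\ge1$. Modulo $t^{\nu+1}$, we then have an isospectral deformation over $K[\epsilon]$ with $\epsilon=t^\nu$. By Lemma \ref{th:firstorder}(a), the first operation with $\psi(z)\equiv z+t^\nu\xi(z)$ makes $f_t\equiv f\bmod t^{\nu+1}$. By Lemma \ref{th:firstorder}(b), the second operation then makes $h_t\equiv h\bmod t^{\nu+1}$.

By induction, $\tau(\theta(f))=\theta(f_t)$ is congruent to $\theta(f)$ modulo every power of $t$. This contradicts the choice of $\tau$.
\end{proof}

\begin{proof}[Proof of Corollary $\ref{cor:mcmullen}$]
(a) The scheme $\Rat_d\times_{\bZ}\Rat_d$ is noetherian. So there is $n_0$ such that two maps whose first $n_0$ spectra agree have all their spectra in common.

Let $k$ be algebraically closed, and let $X\subset\Rat_d(k)$ be the set of separable non-exceptional maps with the prescribed spectra. Let $Y$ be an irreducible component of the Zariski closure of $X$. The generic member of $Y$ has all its multipliers in $k$. If it were inseparable or exceptional, then so would be all members of a dense open subset of $Y$, and such a subset meets $X$. By Theorem \ref{th:mcmullen}, the generic member is therefore conjugate to a map over $k$. So $Y$ lies in a single conjugacy class.

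(b) By Theorem \ref{th:mcmullen}, we may assume that $f$ is exceptional. By Lemma \ref{th:orbifold}, the support $P$ of $\Delta$ has two, three or four points.

If $\#P=2$, then both coefficients are $1$. So $P$ is totally invariant by \eqref{eq:orb}, and $f$ is conjugate to $z^{\pm d}$.

If $\#P=3$, normalize $P=\{0,1,\infty\}$. Tame covers of $\bP^1\setminus P$ over $K$ descend to $k$ \cite[Expos\'e XIII]{SGA}. So $f=g\circ\psi$ with $g\in k(z)$ and $\psi\in\mathrm{PGL}_2(K)$. Since $\psi(P)\subset g^{-1}(P)\subset\bP^1(k)$, the map $\psi$ is also defined over $k$.

If $\#P=4$, then all coefficients are $1/2$. So $2$ is a ramification index, and the characteristic is not $2$. Let $b$ be a squarefree polynomial such that $(\rd z)^2/b$ has polar divisor $P$. Then $f^*$ multiplies this form by a non-zero constant $a^2$, and
\begin{gather*}
 (z,y)\mapsto(f(z),f'(z)y/a)
\end{gather*}
is a self-map of the elliptic curve $E:y^2=b(z)$. Take a point over $P$ as the origin. The self-map commutes with $-1$, so it is an endomorphism followed by a translation by a $2$-torsion point. If $j(E)\in k$, then all these data descend to $k$. Otherwise $j(E)$ is transcendental over the prime field, so $\operatorname{End}E=\bZ$ and $f$ is a flexible Latt\`es map.
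\end{proof}

\section{Proof of Theorem \ref{th:finite}}\label{sec:finite}

If $f^*\omega=\omega$, then by \eqref{eq:excmult} all but finitely many cycles have an $r$-th root of unity as their multiplier.

Conversely, suppose that all but finitely many cycles have their multipliers in $\bF_q$. Choose $z$ and $\lambda$ as in Section \ref{sec:mcmullen}. Only finitely many cycles contain a critical point, so $1-(\lambda^{[n]})^{q-1}$ vanishes on $\Fix(f^n)$ outside a finite set independent of $n$. By Lemma \ref{th:reduced},
\begin{gather*}
 \phi^{[n]}\bigl(1-\lambda^{[n]}-(\lambda^{q-1})^{[n]}+(\lambda^q)^{[n]}\bigr)\in I_n\quad\text{for every }n\ge1.
\end{gather*}
Apply Proposition \ref{th:livsic} to $A=1$ and $B=\lambda\oplus\lambda^{q-1}\oplus\lambda^q$. It shows that $M_{\lambda^r}$ is trivial for some $r\in\{1,q-1,q\}$. By (D2), $\lambda^r=\sigma u/u$ for some $u\in K(z)^*$. Then $\omega:=(\rd z)^r/u$ satisfies $f^*\omega=\omega$. \qed

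\end{document}
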